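# Almgren's main analytic estimate for integral varifolds without holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study integral varifolds near a plane of arbitrary integer multiplicity $Q$. We assume that their mean curvature is summable with an exponent larger than their dimension, and that the dimension is at most three or the codimension at most two. Suppose almost every fibre over the plane is met at least $Q$ times, as is automatic for integral cycles of small cylindrical excess. We prove that the super-quadratic tilt-excess is then bounded by the quadratic one. Consequently, in these dimensions, Almgren's main analytic estimate and his approximation theorem hold without any minimising hypothesis. We also obtain the optimal height bound, and strong convergence of blow-ups to Hölder continuous stationary $Q$ valued functions. The proofs rest on a frequency formula which has a favourable sign for frequencies below one.

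**Keywords.** Integral varifold, stationary integral current, super-quadratic tilt-excess, reverse Hölder inequality, height bound, frequency, $Q$ valued function.

## Introduction

### Overview

An area minimising current with small excess $E$ over a plane of multiplicity $Q$ agrees with a Lipschitzian $Q$ valued graph outside a set of measure $O(E^{1+\gamma})$. This superlinear bound, Almgren's main analytic estimate, is the basis of his regularity theory in higher codimension, see [Alm, §3] and [DS2]. Both proofs construct competitors.

Kolasiński and Menne [KM] showed that the estimate has no counterpart for integral varifolds of bounded mean curvature, even almost everywhere and in codimension one. Catenoids show that stationarity does not restore it. All these examples have *holes*, that is, parts of the plane which are covered fewer than $Q$ times. The currents in Almgren's theorem have no holes, for a topological reason unrelated to minimality.

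We prove that the absence of holes is sufficient if the dimension is at most three or the codimension at most two. The multiplicity is arbitrary, and no stability, graphicality or regularity is assumed. There are three main conclusions.

Firstly, the tilt satisfies a reverse Hölder inequality. Almgren's estimate and his approximation theorem follow, see Theorems A and C.

Secondly, the varifold lies in at most $Q$ layers of thickness $O(E^{1/2})$, see Theorem B. Thus two sheets cannot be joined by a neck whose energy is small compared with their squared distance.

Thirdly, linearisation loses no energy and produces Hölder continuous critical points of the Dirichlet integral, see Theorem D.

### Known results

We work in the following setting. The notation is collected in Section 1.

**General hypotheses.** *Let $m,n,Q$ be positive integers with $2\le m<n$, and let $m<p<\infty$, $\beta=1-m/p$, $a\in\mathbf R^m$, $0<r<\infty$, $0\le\Lambda<\infty$. Let $V$ be an $m$ dimensional integral varifold of finite mass in the cylinder $\mathbf C(a,r)=\mathbf U(a,r)\times\mathbf R^{n-m}$ such that*
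$$\delta V(X)=-\int\mathbf h\bullet X\,d\|V\|\quad\text{for all test fields }X,\qquad \int|\mathbf h|^p\,d\|V\|\le\Lambda^p .$$
*Assume that $V$ has no holes:*
$$N(x):=\sum_{y\in\mathbf R^{n-m}}\Theta^m(\|V\|,(x,y))\ge Q\quad\text{for }\mathscr L^m\text{ almost all }x\in\mathbf U(a,r).$$
*With $\mathbf p(x,y)=x$, define the excess measure and the excess by*
$$e=\mathbf p_\#\|V\|-Q\mathscr L^m,\qquad E(x,s)=s^{-m}e(\mathbf U(x,s))+\Lambda^2s^{2\beta}.$$
*Let $\tau(z)$ be the projection onto the tangent plane at $z$, let $T=\mathbf R^m\times\{0\}$, and let $\theta=2^{-1/2}|\tau-T_\natural|$ be the tilt.*

There are no holes if $V$ is associated to an integral current $S$ with $\mathbf p_\#S=Q[\![\mathbf U(a,r)]\!]$. This is Almgren's hypothesis, and $e$ is then the excess measure of [DS2]. The same is true if the equation holds modulo an integer $\nu\ge2Q$, or if $V$ is a Lipschitzian $Q$ valued graph. In the following questions $E=E(a,r)$ is small.

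**Question 1.** *Is the $q$-th mean of $\theta$ bounded by its quadratic mean and $\Lambda r^\beta$ for some $q>2$? Does Almgren's superlinear estimate hold?*

Superlinear estimates are known for minimisers, see [Alm] and [DS2], and for minimisers modulo $\nu$, see [DHMS]. Hirsch and Spolaor [HS] obtained higher integrability for stationary Lipschitzian two-valued graphs. If holes are allowed, the answer is negative, see [KM, Question 1, Theorem C] and the discussion of catenoids by Brena, Decio and De Lellis [BDD].

The recent proofs that stationary integral varifolds are regular almost everywhere [O1], and outside a set of dimension $m-1$ [O2], bypass Question 1. They bound $2e-\mathbf p_\#(\theta^2\|V\|)$ from above, in a weak sense, by $E\exp(-F_Q(\log(1/E)))$, where $F_Q(t)=t^{o(1)}$, see [O1, Theorem 3.1]. For stationary hypersurfaces without holes this bounds the integral of $\theta^4$ by the same quantity. That gain is smaller than any power of $E$ and does not give a reverse Hölder inequality.

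**Question 2.** *Does the support lie in $Q$ layers of thickness $O(rE^{1/2})$?*

For minimisers, height bounds of this order are due to Krummel and Wickramasekera [KW] and to De Lellis, Minter and Skorobogatova [DMS]. For general stationary varifolds the known thickness is of order $|\log E|^{1-1/m}E^{1/m}$ in terms of the tilt-excess, see Menne [M1] and [BDD]. Catenoids show that the order $E^{1/2}$ fails for them.

**Question 3.** *Do the normalised approximating functions converge in energy, and is the limit continuous?*

For minimisers this is part of Almgren's theory. Without minimality, [HS] and [O2] work with measure valued limits. Becker-Kahn, Minter and Wickramasekera [BMW] prove an $\varepsilon$-regularity theorem for $Q=2$ under a topological condition. Krummel, Minter and Wickramasekera [KMW] treat higher multiplicities assuming $\varepsilon$-regularity.

### Results of the present article

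We answer the three questions in the affirmative under the following condition.

**Dimension condition.** *Either $m\le3$ or $n-m\le2$.*

In Theorems A–D the general hypotheses and the dimension condition are assumed. The positive numbers $\varepsilon,\gamma,\Gamma$ and the exponent $q>2$ depend only on $m,n,p,Q$.

**Theorem A** (see 5.4). *If $E=E(a,r)\le\varepsilon$, then*
$$\Big(r^{-m}\int_{\mathbf C(a,r/2)}\theta^q\,d\|V\|\Big)^{1/q}\le\Gamma\Big(r^{-m}\int_{\mathbf C(a,r)}\theta^2\,d\|V\|\Big)^{1/2}+\Gamma\Lambda r^\beta,$$
*and every Borel subset $A$ of $\mathbf U(a,r/2)$ satisfies*
$$e(A)\le\Gamma\big(E^\gamma+(r^{-m}\mathscr L^m(A))^\gamma\big)E\,r^m .$$

The second inequality is Almgren's estimate in the form of [DS2, Theorem 7.1].

**Theorem B** (see 4.1). *If $E=E(a,r)\le\varepsilon$, there are $y_1,\dots,y_Q\in\mathbf R^{n-m}$ with*
$$\operatorname{spt}\|V\|\cap\mathbf C(a,r/2)\subset\bigcup_{i=1}^Q\mathbf R^m\times\mathbf B(y_i,\Gamma rE^{1/2}).$$

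**Theorem C** (see 6.1). *If $E=E(a,r)\le\varepsilon$, there are a function $f:\mathbf U(a,r/4)\to\mathbf Q_Q(\mathbf R^{n-m})$ and a Borel set $Y\subset\mathbf U(a,r/4)$ such that $V$ agrees with the graph of $f$ over $\mathbf U(a,r/4)\setminus Y$ and*
$$\operatorname{Lip}f\le\Gamma E^\gamma,\qquad \mathscr L^m(Y)+\|V\|(\mathbf p^{-1}[Y])\le\Gamma E^{1+\gamma}r^m,$$
$$\Big|e(A)-\tfrac12\int_A|Df|^2\,d\mathscr L^m\Big|\le\Gamma E^{1+\gamma}r^m\quad\text{for Borel sets }A\subset\mathbf U(a,r/4).$$

**Theorem D** (see 6.2). *Let $V_j$ satisfy the hypotheses in $\mathbf C(0,1)$, and let $\delta_j\to0+$. Suppose $E_j(0,1)\le\delta_j^2$, $\Lambda_j/\delta_j\to0$, and $|y|\le\delta_j$ on $\operatorname{spt}\|V_j\|$. Let $f_j$ be the functions constructed for Theorem C.*

*Then a subsequence of $f_j/\delta_j$ converges in $L^2$ and in Dirichlet energy. The limit is Hölder continuous and is stationary for the Dirichlet integral under inner and outer variations.*

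For integral cycles this reverses the negative answers to Questions 1 and 3 of [KM].

**Theorem E** (see 7.1). *Let $V$ be associated to an $m$ dimensional integer multiplicity rectifiable current without boundary in an open subset of $\mathbf R^n$, where $2\le m<n$ and the dimension condition holds. Suppose $\delta V=-\mathbf h\|V\|$ with $\mathbf h$ locally in $L^p(\|V\|)$ for some $m<p<\infty$.*

*Then for $\|V\|$ almost all $c$ there are $q>2$ and $\Gamma<\infty$ such that, for all small $r>0$,*
$$\Big(r^{-m}\!\int_{\mathbf B(c,r/2)}\!|\tau-\tau(c)|^qd\|V\|\Big)^{\frac1q}\le\Gamma\Big(r^{-m}\!\int_{\mathbf B(c,r)}\!|\tau-\tau(c)|^2d\|V\|\Big)^{\frac12}+\Gamma\Big(r^{p-m}\!\int_{\mathbf B(c,r)}\!|\mathbf h|^pd\|V\|\Big)^{\frac1p}.$$
*In particular, the left side is $O(r)$ as $r\to0+$.*

The exponent $q$ necessarily depends on the multiplicity, see 7.2.

### Outline of the proofs

**Theorem B.** Consider the frequency whose numerator is twice the excess measure and whose denominator is the squared height. Its derivative contains the product of $2e-\mathbf p_\#(\theta^2\|V\|)$ with one minus the frequency. Without holes the first factor is nonnegative if $m=2$ or $n-m\le2$. For $m=3$ a small correction of $e$ has the same effect. Hence a small frequency stays small as the radius decreases, see 3.3.

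We combine this with a downward induction on the number of pieces into which the support is known to separate. Suppose one piece is much thicker than $E^{1/2}$ and no further separation occurs. Then the inductive hypothesis forces the same situation over some ball of half the radius. We obtain an infinite sequence of such balls. Along it, connectedness makes the thickness decay linearly, whereas small frequency allows only slower decay.

**Theorem A.** Theorem B improves at small scales to a continuity estimate for the heights. If the mean of $\theta$ is much smaller than $E^{1/2}$, the heights at different base points nearly agree. The layers are then much thinner than $E^{1/2}$, and the excess decays. This is a weak reverse Hölder inequality, to which Gehring's lemma applies after a truncation of $e$.

**Theorems C–E** are deduced from Theorems A and B.

### An open problem

We have not been able to remove the dimension condition. It is used only in the algebraic inequalities (2.2).

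**Question 4.** *Do Theorems A and B hold if $m\ge4$ and $n-m\ge3$?*

### Organisation of the paper

Section 1 fixes the notation and Section 2 collects local estimates. Section 3 contains the frequency formula, Section 4 the height bound, and Section 5 the reverse Hölder inequality. Sections 6 and 7 give the applications.

## 1. Notation

We use the conventions of [KM, §1], with the following additions. Points of $\mathbf R^n$ are written $z=(x,y)$, and $x$ and $y$ are also regarded as horizontal and vertical vectors of $\mathbf R^n$. Open and closed balls are $\mathbf U$ and $\mathbf B$, and $\boldsymbol\alpha(m)=\mathscr L^m(\mathbf U(0,1))$. For functions with values in $\mathbf Q_Q(\mathbf R^{n-m})$, metrised by $\mathscr G$, we follow [DS1].

**Standing conventions.** In Sections 2–6 the general hypotheses and the dimension condition hold. We write $\mu=\|V\|$ and $\tau^\perp=1-\tau$. All balls $\mathbf U(c,s)\subset\mathbf R^m$ under consideration lie in $\mathbf U(a,r)$.

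We write $A\lesssim B$ if $A\le\Gamma B$. Unless stated otherwise, $\Gamma$ and all smallness thresholds depend only on $m,n,p,Q$. The hypotheses and $E$ are preserved by restriction to a smaller cylinder, by translations and by homotheties. In proofs we therefore normalise the given ball to be $\mathbf U(0,1)$. We often use
$$E(x,t)\le(s/t)^mE(c,s)\quad\text{if }\mathbf U(x,t)\subset\mathbf U(c,s).$$

**Additional terminology.** The *heights* of a set $Z\subset\mathbf R^n$ are the $y$ components of its points, and $\operatorname{osc}Z$ is the diameter of the set of heights. The *support over* $\mathbf U(c,s)$ is $\operatorname{spt}\mu\cap\mathbf C(c,s)$. A *piece* over $\mathbf U(c,s)$ is a relatively open and closed subset of that set. The restriction of $V$ to a piece has mean curvature $\mathbf h$ in $\mathbf C(c,s)$, but may have holes.

A ball $\mathbf U(c,s)$ is *flat* if $E(c,s)\le\varepsilon_0$, where $0<\varepsilon_0\le1$ is fixed so small that 2.2–2.4 hold.

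**Results used.**

**1.1** ([S, 17.7, 17.8]). If $z\in\operatorname{spt}\mu$, then $\Theta^m(\mu,z)\ge1$. Moreover, $(s^{-m}\mu\,\mathbf B(z,s))^{1/p}+\Lambda s^\beta/(p-m)$ is nondecreasing while the ball remains in the cylinder. This also applies to each piece.

**1.2** (Brakke [B, 5.8]). For $\mu$ almost all $z$, the vector $\mathbf h(z)$ is perpendicular to the tangent plane.

**1.3** (Gehring, Giaquinta and Modica, see [G, Chapter V, Proposition 1.1]). There is $\eta_0=\eta_0(m)>0$ with the following property. Suppose $g\ge0$ is summable on $\mathbf U(0,1)$, and let $(g)_{x,s}$ denote its mean over $\mathbf U(x,s)$. Assume
$$(g)_{x,s/64}\le\eta_0(g)_{x,s}+b\big((g^{1/2})_{x,s}^2+\Lambda^2\big)\quad\text{whenever }\mathbf U(x,s)\subset\mathbf U(0,1).$$
Then $\int_{\mathbf U(0,3/4)}g^{1+\gamma_0}\le\Gamma\big(\int_{\mathbf U(0,1)} g+\Lambda^2\big)^{1+\gamma_0}$, where $\gamma_0>0$ and $\Gamma$ depend on $m$ and $b$. A finite covering reduces this form to the usual one.

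## 2. Pieces and their multiplicities

This section records the algebraic inequalities in which the dimension condition enters. It also supplies three local estimates.

**2.1.** Let $1\ge b_1\ge\dots\ge b_m\ge0$ be the eigenvalues of the form $\xi\mapsto|\tau^\perp\xi|^2$ on $T$. At most $n-m$ of them are nonzero, and $\theta^2=\sum b_i$. Define
$$J=\prod(1-b_i)^{1/2},\qquad\sigma^2=\sum b_i(1-b_i),\qquad\kappa=(\theta^2-2(1-J))^+ .$$
Thus $J$ is the tangential Jacobian of $\mathbf p$, and $J\theta\le\sigma\le\theta$. For horizontal $\xi$ and vertical $w$ we have $|\tau^\perp\xi|\le\theta|\xi|$ and $|\tau(\xi)\bullet w|\le\sigma|\xi||w|$.

From $1-\theta^2\le J^2\le J\le1-(b_1+b_2)/2$ we obtain
$$1-J\le\theta^2\le m(1-J).\tag{2.1}$$
Moreover,
$$\kappa=0\ \text{ unless }m=3,\qquad\kappa\le b_m,\qquad\kappa\le\theta^4/4,\qquad1-J-\kappa\ge\sigma^2/2.\tag{2.2}$$
The first two assertions follow from $b_1+b_2\le2(1-J)$ and the dimension condition. The third follows from $J\le\exp(-\theta^2/2)$. The fourth is clear if $\kappa=0$. Otherwise $m=3$, and with $c_i=1-b_i$ the inequality of arithmetic and geometric means gives
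$$1-J-\kappa=\sum c_i-3J\ge\sum c_i(1-c_i^{1/2})\ge\sigma^2/2.$$

By the area formula, $\mathbf p_\#(J\mu)=N\mathscr L^m$. The absence of holes therefore yields
$$e=\mathbf p_\#((1-J)\mu)+(N-Q)\mathscr L^m\ge\mathbf p_\#((1-J)\mu).\tag{2.3}$$
Suppose $e$ is absolutely continuous, with density $g$, on some Borel set. Then $J>0$ at $\mu$ almost all points above that set, and the area formula gives $1/J-1\le g\circ\mathbf p$ there.

**2.2.** By 1.1 and the finiteness of $\mu$, the support is compact over compact subsets of the base. Test fields thus need compact support only in $x$. If $E(c,s)\le1$, then (2.1), (2.3) and Hölder's inequality give
$$\mu\,\mathbf C(c,s)\lesssim s^m,\qquad\int_{\mathbf C(c,s)}\theta^2d\mu\lesssim s^mE(c,s),\qquad\int_{\mathbf C(c,s)}|\mathbf h|^2d\mu\lesssim\Lambda^2s^{m-2+2\beta}.$$
We shall use two further observations.

1. If $\mathbf U(c,2s)$ is flat, the heights of the support over $\mathbf U(c,s)$ can be covered by $\Gamma$ balls of radius $s$. Indeed, support points with $s$ separated heights are centres of disjoint balls of mass $\gtrsim s^m$.
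2. If the heights of a piece are covered by $l$ closed balls of radius $d$, it is a disjoint union of at most $l$ pieces $Z$ with $\operatorname{osc}Z\le2ld$. For this, take the components of the union of the balls.

**2.3 Lemma.** *Suppose $\mathbf U(c,s)$ is flat and $\delta=s^{-m}\int_{\mathbf C(c,s)}\theta^2d\mu+\Lambda^2s^{2\beta}$. Then every piece $Z$ over $\mathbf U(c,s)$ has a multiplicity $Q_Z\in\{0,1,2,\dots\}$ with the following properties.*

1. *The total variation of $\mathbf p_\#(\mu\llcorner Z)-Q_Z\mathscr L^m$ on $\mathbf U(c,3s/4)$ is $\lesssim\delta s^m$. Multiplicities are additive, and the whole support has multiplicity $Q$. In particular, $E(c,3s/4)\lesssim\delta$.*
2. *If $Z$ meets $\mathbf C(c,2s/3)$, then $Q_Z\ge1$. Hence there are at most $Q$ disjoint such pieces.*
3. *Let $\mathbf U(x,t)\subset\mathbf U(c,3s/4)$ and $t\ge2^{-12}s$. If $Q_Z\ge1$, then $Z$ meets $\mathbf C(x,t)$. If $\mathbf U(x,t)$ is flat, then $Z\cap\mathbf C(x,t)$ has multiplicity $Q_Z$.*

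*Proof.* Let $\nu=\mathbf p_\#(\mu\llcorner Z)$ and $N_Z\mathscr L^m=\mathbf p_\#(J\mu\llcorner Z)$. The function $N_Z$ is integer valued, and $\nu-N_Z\mathscr L^m$ is nonnegative with mass at most $\delta$.

Testing with horizontal fields depending only on $x$, and using 1.2, we find
$$\partial_j\nu=\sum_i\partial_iF_{ij}+g_j\quad\text{in }\mathbf U(0,1),$$
where the measures $F_{ij}$ and $g_j$ have total variation $\lesssim\delta$. Let $\Phi$ be the fundamental solution of the Laplacian, and put
$$u=\sum\partial_i\partial_j\Phi*F_{ij}+\sum\partial_j\Phi*g_j .$$
Then $|u(\varphi)|\lesssim\delta\|\varphi\|_{C^2}$ for test functions $\varphi$ in $\mathbf U(0,1)$, and $\nu-u$ is harmonic there. Testing the equation with radial mollifiers gives $|D(\nu-u)|\lesssim\delta$ on $\mathbf U(0,7/8)$. So $\nu-u$ is within $\Gamma\delta$ of a constant $c_0$ on that ball.

The weak $(1,1)$ inequality of Calderón and Zygmund applies uniformly to the mollifications of $u$. Passing to the limit almost everywhere gives
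$$\mathscr L^m(\mathbf U(0,7/8)\cap\{|N_Z-c_0|>t\})\lesssim\delta/t\quad\text{for }t>0 .$$
Taking $t=\Gamma\delta$ shows that $c_0$ is within $\Gamma\delta$ of an integer $Q_Z\ge0$. Taking $t=1/2$ shows that $N_Z=Q_Z$ outside a set of measure $\lesssim\delta$; in particular $Q_Z\lesssim1$.

Hence the negative part of $\nu-Q_Z\mathscr L^m$ has mass $\lesssim\delta$ on $\mathbf U(0,7/8)$. The integral of this signed measure against a fixed cut-off function is also $O(\delta)$. This proves the variation bound.

If $Z$ meets $\mathbf C(0,2/3)$, then $\nu\,\mathbf U(0,3/4)\gtrsim1$ by 1.1. Since $\delta\lesssim\varepsilon_0$, the remaining assertions follow from the variation bound. ∎

**Remark.** This is a form of Allard's strong constancy lemma [All]. For stationary varifolds the same statement and argument appear in [O1, Section 2].

**2.4 Lemma.** *Suppose $Z$ is a piece over a flat ball $\mathbf U(c,s)$ and $y_0\in\mathbf R^{n-m}$. Then*
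$$\sup_{Z\cap\mathbf C(c,s/2)}|y-y_0|\lesssim s^{-m}\int_Z|y-y_0|\,d\mu+\Lambda s^{1+\beta},\tag{2.4}$$
$$\int_{Z\cap\mathbf C(c,s/2)}\theta^2d\mu\lesssim(\operatorname{osc}Z)\int_Z(s^{-1}\sigma+|\mathbf h|)\,d\mu.\tag{2.5}$$

*Proof.* Fix $\zeta\in Z\cap\mathbf C(0,1/2)$. For $\epsilon>0$ and $0<t<1/2$ put
$$u=(|y-y_0|^2+\epsilon^2)^{1/2},\qquad\psi=(1-|z-\zeta|^2/t^2)^+,\qquad X=u\psi^2(z-\zeta)+\tfrac16t^2\psi^3\nabla u .$$
Convexity of $u$ gives $\tau\bullet DX\ge mu\psi^2-4u\psi|z-\zeta|^2/t^2$. Using $\operatorname{Lip}u\le1$ and 1.1, we obtain
$$t\frac d{dt}\Big(t^{-m}\int_Zu\psi^2d\mu\Big)\ge t^{-m}\int_Z\mathbf h\bullet X\,d\mu\ge-\Gamma\Lambda t^\beta(u(\zeta)+t).$$
Integrate from $0$ to $1/2$. Since $\Theta^m(\mu,\zeta)\ge1$ and $\Lambda$ is small, the term $\Gamma\Lambda u(\zeta)$ can be absorbed. Letting $\epsilon\to0$ gives (2.4).

For (2.5), test on $Z$ with $\varphi(x)(y-y_1)$, where $y_1$ is a height of $Z$ and $\varphi$ is a cut-off function. ∎

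**2.5 Lemma.** *If $E(c,s)$ is sufficiently small, then $e(\mathbf U(c,s/2))\lesssim\int_{\mathbf C(c,s)}\sigma^2d\mu$.*

*Proof.* Let $\lambda=\frac12\min\{\varepsilon_0,\boldsymbol\alpha(m)\}$. Let $B$ consist of those $x\in\mathbf U(0,1/2)$ for which $e(\mathbf U(x,t))>\lambda t^m$ for some $t\le1/2$.

For $x\in B$ let $t=t(x)$ be the supremum of these radii. If $E(0,1)$ is small, then $t\le1/40$, and the balls about $x$ of radii $2t$, $4t$ and $8t$ are flat. By 2.2, the support over $\mathbf U(x,4t)$ splits into pieces with $\operatorname{osc}\lesssim t$. Therefore 2.3(1) and (2.5) give
$$\lambda\lesssim t^{-m}\int_{\mathbf C(x,2t)}\theta^2d\mu+\Lambda^2\lesssim\Big(t^{-m}\int_{\mathbf C(x,4t)}\sigma^2d\mu\Big)^{1/2}+\Lambda .$$
As $\Lambda$ is small, it follows that $e(\mathbf U(x,20t))\lesssim t^m\lesssim\int_{\mathbf C(x,4t)}\sigma^2d\mu$. Vitali's covering lemma now bounds $e(B)$ as required.

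On $\mathbf U(0,1/2)\setminus B$ we have $e\le\frac12\mathscr L^m$. By 2.1, $N=Q$ almost everywhere on this set and $J\ge2/3$ almost everywhere above it. There $e=\mathbf p_\#((1-J)\mu)$ and $1-J\le\theta^2\lesssim\sigma^2$. ∎

## 3. Small frequencies

Here we prove that a small frequency remains small at smaller radii, see 3.3. The absence of holes is used through the sign of $P$ below.

**3.1.** Suppose the support over $\mathbf U(0,1)$ is partitioned into pieces $Z_1,\dots,Z_k$, and $y_1,\dots,y_k\in\mathbf R^{n-m}$. Put $v(z)=y-y_i$ for $z$ near $Z_i$. For $0<s\le1$ let
$$\omega=(1-|x|^2/s^2)^+,\qquad E(s)=E(0,s),\qquad M(s)=\sup\{|v(z)|:z\in\operatorname{spt}\mu\cap\mathbf C(0,s)\},$$
and define the following functions of $s$:
$$K=s^{2-m}\!\int\omega^3\kappa\,d\mu,\qquad G=s^{2-m}\!\int\omega^3de-K,\qquad D=s^{2-m}\!\int\omega^3\theta^2d\mu,$$
$$W=6s^{-m}\!\int\omega^2|v|^2d\mu,\qquad I=6s^{-m}\!\int\omega^2\,\tau(x)\bullet v\,d\mu,$$
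$$A=6s^{-m}\!\int\omega^2\big(|\tau^\perp x|^2-\kappa|x|^2\big)d\mu,\qquad P=2G+3K-D .$$
From (2.2), (2.3) and the definition of $\kappa$ we have
$$A\ge0,\qquad P\ge0,\qquad G\ge\tfrac12s^{2-m}\int\omega^3\sigma^2d\mu .\tag{3.1}$$
Note that $s^mW(s)$ is nondecreasing. Where $W>0$, the *frequency* is $F=2G/W$.

**3.2 Lemma.** *If $s<1$ and $E(s)\le1$, then*
$$sG'=P+A+R_1,\qquad D=I+R_2,\qquad sW'=2I+R_3,\qquad I\le(AW)^{1/2}+R_4,$$
*where*
$$|R_1|\lesssim sE(s)^{1/2}\Lambda s^{1+\beta},\quad|R_2|\lesssim W^{1/2}\Lambda s^{1+\beta},\quad|R_3|\lesssim M^2E(s),\quad0\le R_4\lesssim sME(s).$$
*If also $W>0$ and $F\le1$, then*
$$sF'\ge-2W^{-1}\big(|R_1|+F(|R_2|+|R_3|+2R_4)\big).\tag{3.2}$$

*Proof.* The tangential divergence of $\omega^3x$ is
$$\omega^3(m-\theta^2)-6s^{-2}\omega^2(|x|^2-|\tau^\perp x|^2).$$
Testing with this field gives
$$s(G+K)'=2(G+K)-D+6s^{-m}\!\int\omega^2|\tau^\perp x|^2d\mu+R_1,\qquad R_1=s^{2-m}\!\int\omega^3\mathbf h\bullet x\,d\mu .$$
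Since $\kappa=0$ unless $m=3$, we have $sK'=-K+6s^{-m}\int\omega^2\kappa|x|^2d\mu$. Subtracting yields the first identity.

Testing with $\omega^3v$ and with $6\omega^2|v|^2x$ yields the second and third identities, with
$$R_2=-s^{2-m}\!\int\omega^3\mathbf h\bullet v\,d\mu,\qquad R_3=6s^{-m}\!\int|v|^2\big(4s^{-2}\omega|\tau^\perp x|^2-\omega^2\theta^2+\omega^2\mathbf h\bullet x\big)d\mu .$$
By 1.2, $|\mathbf h\bullet x|\le\theta|\mathbf h||x|$. The bounds on $R_1,R_2,R_3$ now follow from 2.2.

Next, $\tau(x)\bullet v=-\tau^\perp(x)\bullet v$, and (2.2) gives
$$|\tau^\perp x|\le(|\tau^\perp x|^2-\kappa|x|^2)^{1/2}+\theta^2|x|/2 .$$
The Cauchy–Schwarz inequality proves the bound for $I$.

Finally, $I=2G+3K-P-R_2\ge FW-P-R_2$. Writing $-FI=-2FI+FI$, we obtain
$$\begin{aligned}\tfrac12WsF'&=P+A-FI+R_1-\tfrac12FR_3\\&\ge(1-F)P+(A^{1/2}-FW^{1/2})^2-|R_1|-F(|R_2|+|R_3|+2R_4).\end{aligned}$$
The first two terms on the right are nonnegative. ∎

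**3.3 Lemma.** *Let $1\le L<\infty$. For every $\nu>0$ which is sufficiently small in terms of $L$, there is $\delta>0$ with the following property. Suppose $\Lambda>0$, $0<\rho\le1/8$, and*
$$E(1)\le\delta W(1/8),\qquad M(s)\le Ls\quad\text{for }\rho\le s\le1 .$$
*Then $W(s)/s$ is nonincreasing on $[\rho,1]$, and on this interval*
$$s^2E(s)\le\nu W(s),\qquad W(s)\lesssim M(s)^2 .$$

*Proof.* In this proof the implicit constants may depend on $L$, but not on $\nu$, $\delta$ or $\rho$.

For $1/8\le s\le1$ we have $0<s^2E(s)\lesssim\delta W(s)$. So, for small $\delta$, the assertion
$$s^2E(s)\le\nu W(s)\quad\text{for }t\le s\le1\tag{$*_t$}$$
holds with $t=1/8$. Assume $(*_t)$ for some $t\in[\rho,1/8]$, and let $t'=\max\{t/2,\rho\}$. We prove $(*_{t'})$ together with the other conclusions on $[t',1]$. Finitely many repetitions then prove the lemma.

For $s\ge t$ we have $W(s)\lesssim M(s)^2(1+E(s))$. Thus $(*_t)$ gives $E(s)\lesssim\nu(1+E(s))$, and so $E(s)\lesssim\nu$. This bound extends to $[t',1]$. Hence all these balls are flat and $W\lesssim M^2$ there.

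By 3.2,
$$|sW'|\le2D+2|R_2|+|R_3|\lesssim s^2E(s)+(s^2E(s)W)^{1/2}.$$
On $[t,1]$ this is $\lesssim\nu^{1/2}W(s)$. On $[t',t]$ it is $\lesssim\nu^{1/2}W(t)$, which implies $W(s)\ge W(t)/2$ there. Consequently, for small $\nu$,
$$s^2E(s)\lesssim\nu W(s)\quad\text{and}\quad W(s)/s\text{ is nonincreasing}\qquad\text{on }[t',1].$$
In particular $F\lesssim\nu$, so $F\le1$. Since $W(t')\lesssim t'^2$ and $\Lambda^2\lesssim\delta W(1)$, we also get
$$W(s)/s^2\lesssim t'/s,\qquad\Lambda^2s^{2+2\beta}\lesssim\delta sW(s).\tag{3.3}$$

For $t'\le s\le1/4$, estimate (2.4) on $\mathbf U(0,2s)$ gives
$$M(s)^2\lesssim W(4s)+\Lambda^2s^{2+2\beta}\lesssim W(s).$$
Inserting these bounds into (3.2) yields
$$sF'(s)\ge-\Gamma(\delta s)^{1/2}-\Gamma\nu^2(t'/s)^{1/2}\quad\text{for }t'\le s\le1/4 .$$
We integrate against $ds/s$ and use that $F\lesssim\delta$ on $[1/4,1]$. This gives $F\lesssim\delta^{1/2}+\nu^2$ on $[t',1]$, with a constant independent of $t'$.

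For $t'\le s\le t$, Lemma 2.5 on $\mathbf U(0,2s)$, together with (3.1) and (3.3), now gives
$$s^2E(s)\lesssim G(4s)+\Lambda^2s^{2+2\beta}\lesssim(\delta^{1/2}+\nu^2)W(s).$$
Choosing first $\nu$ and then $\delta$ small proves $(*_{t'})$. ∎

**3.4 Remark.** The frequency method is Almgren's [Alm]. A frequency relative to a plane was introduced for minimisers in [KW]. The signed measure $2e-\mathbf p_\#(\theta^2\mu)$ is central in [O1], where its nonnegativity in an integrated sense at selected centres is used to compare mass and height. Here the sign is available at every centre and radius.

## 4. The height bound

This section contains the main step, the proof of Theorem B. A single piece may have holes. We therefore keep all pieces together and argue by induction on their number.

**4.1 Theorem.** *If $E=E(a,r)$ is sufficiently small, the support over $\mathbf U(a,r/2)$ is a disjoint union of at most $Q$ pieces $Z$ with $\operatorname{osc}Z\lesssim rE^{1/2}$.*

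*Proof.* By increasing $\Lambda$ slightly and passing to the limit, we may assume $\Lambda>0$. Consider the following statement.

$(H_k)$ *There are $\varepsilon_k>0$ and $\Gamma_k\ge2$ with this property. Suppose $E(c,s)\le\varepsilon_k$ and $k$ disjoint pieces over $\mathbf U(c,s)$ meet $\mathbf C(c,s/2)$. Then the heights of the support over $\mathbf U(c,s/\Gamma_k)$ can be covered by $\Gamma_k$ balls of radius $\Gamma_ksE(c,s)^{1/2}$.*

By 2.3(2), $(H_{Q+1})$ is vacuously true. Also, $(H_1)$ implies the theorem. Indeed, applying it to boundedly many balls of radius $r/4$ covers the heights over $\mathbf U(a,3r/4)$ by $\Gamma$ balls of radius $\Gamma rE^{1/2}$. We then use 2.2(2) and 2.3(2) on $\mathbf U(a,3r/4)$.

Assume $(H_{k+1})$. To prove $(H_k)$, normalise $c=0$, $s=1$ and let $E=E(0,1)$ be small. Enlarge one of the $k$ pieces so that they form a partition $Z_1,\dots,Z_k$ of the support. Define
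$$o(x,t)=\max_i\operatorname{osc}(Z_i\cap\mathbf C(x,t)).$$
Call $\mathbf U(x,t)$ *split* if $k+1$ disjoint pieces over it meet $\mathbf C(x,t/2)$. We need two facts.

(a) If $\mathbf U(x,t')$ is flat and split, and $2^{-10}t'\le t\le t'$, then $\mathbf U(x,t)$ is split. This follows from 2.3(2) and (3).

(b) Suppose $\mathbf U(x,t)$ is not split, every $Z_i$ meets $\mathbf C(x,t/2)$, and the heights over $\mathbf U(x,t)$ are covered by $l$ balls of radius $d$. Then $o(x,t/2)\le2ld$. Indeed, subdivide each $Z_i\cap\mathbf C(x,t)$ according to 2.2(2). For each $i$, only one of the resulting pieces can meet $\mathbf C(x,t/2)$.

Put $t_j=2^{-10-j}$. If $\mathbf U(0,t_0)$ is split, then $(H_{k+1})$ gives the conclusion. Next, let $\Delta$ be a large constant, to be fixed below. If $\int_{\mathbf C(0,t_0)}|v|^2d\mu\le\Delta E$ for some choice of $y_1,\dots,y_k$, then (2.4) gives the conclusion. It remains to exclude the case in which $\mathbf U(0,t_0)$ is not split and
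$$\int_{\mathbf C(0,t_0)}|v|^2d\mu>\Delta E\quad\text{for every choice of }y_1,\dots,y_k.\tag{4.1}$$

In this case we construct points $x_0=0,x_1,x_2,\dots$ with $|x_{j+1}-x_j|\le t_j$ such that

$(C_j)$ $\ \mathbf U(x_j,t_j)$ is not split, every $Z_i$ meets $\mathbf C(x_j,t_j/2)$, and $E(x_j,16t_j)\le16^{-m}\varepsilon_0$.

Statement $(C_0)$ holds by 2.3 if $E$ is small. Suppose $x_0,\dots,x_j$ have been constructed.

*The thickness is at most linear in the radius.* By (a), neither $\mathbf U(0,1/2)$ nor any $\mathbf U(x_l,8t_l)$ with $l\le j$ is split. Hence 2.2(1) and (b) give
$$o(0,1/4)\lesssim1,\qquad o(x_l,4t_l)\lesssim t_l\quad\text{for }l\le j.$$
Choose $y_i$ to be a height of $Z_i\cap\mathbf C(x_j,t_j/2)$, and form the quantities of 3.1 about the centre $x_j$. Since $|x_j-x_l|\le2t_l$, we obtain
$$M(s)\le Ls\quad\text{for }t_j/2\le s\le1/16,$$
where $L$ depends only on $m,n,p,Q$. Also $M(t_j/2)\le o(x_j,t_j/2)$.

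*The frequency is small.* Since $\mathbf U(0,t_0)\subset\mathbf U(x_j,2^{-8})$, inequality (4.1) gives $W(2^{-7})\gtrsim\Delta E$. Given a small $\nu$, we can therefore choose $\Delta$, independently of $j$, so that 3.3 applies to $\mathbf U(x_j,1/16)$ after rescaling. It yields
$$t_j^2E(x_j,16t_j)\lesssim\nu W(16t_j)\lesssim\nu W(t_j/2)\lesssim\nu\,o(x_j,t_j/2)^2\lesssim\nu t_j^2,\tag{4.2}$$
$$t_j\Delta E\lesssim W(t_j/2)\lesssim o(x_j,t_j/2)^2\lesssim t_j^2.\tag{4.3}$$

*Some ball of half the radius is not split.* Suppose $\mathbf U(x,t_{j+1})$ were split for every $x\in\mathbf B(x_j,t_j)$. For small $\nu$, (4.2) allows us to apply $(H_{k+1})$ to all these balls. Using boundedly many of them, we cover the heights over $\mathbf U(x_j,t_j)$ by $\Gamma$ balls of radius $\Gamma\nu^{1/2}o(x_j,t_j/2)$. Then (b) gives
$$o(x_j,t_j/2)\lesssim\nu^{1/2}o(x_j,t_j/2).$$
The left side is positive by (4.3), so this is false once $\nu$ is fixed sufficiently small.

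Thus there is $x_{j+1}\in\mathbf B(x_j,t_j)$ such that $\mathbf U(x_{j+1},t_{j+1})$ is not split. Every $Z_i$ meets $\mathbf C(x_{j+1},t_{j+1}/2)$, by 2.3 applied to $\mathbf U(x_j,2t_j)$. Finally, $E(x_{j+1},16t_{j+1})\lesssim\nu$ by (4.2). This proves $(C_{j+1})$.

The construction therefore continues indefinitely. But (4.3) gives $t_j\gtrsim\Delta E>0$ for all $j$, a contradiction. ∎

## 5. Super-quadratic tilt-excess

We first show that the layers become thinner at small scales, see 5.1. From this we derive a weak reverse Hölder inequality, see 5.3, and then Theorem A.

**5.1 Lemma.** *For $0<\eta<1$ there are $\rho>0$ and $\varepsilon>0$ with the following property. If $E(c,s)\le\varepsilon$, there is $t\in[\rho s,s/2]$ such that $t^2E(c,t)\le\eta^2s^2E(c,s)$.*

*Proof.* Let $E=E(0,1)$. By 4.1 we may choose the data of 3.1 over $\mathbf U(0,1/2)$ so that $|v|\lesssim E^{1/2}$. Take $\rho$ small, and then $\varepsilon\le\varepsilon_0\rho^m$. The balls $\mathbf U(0,s)$ with $s\ge\rho$ are flat.

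For $4\rho\le s<1/2$, Lemma 3.2 gives $2D=sW'+2R_2-R_3$, where
$$W\lesssim E,\qquad|R_2|\lesssim sE,\qquad|R_3|\lesssim s^{-m}E^2 .$$
Hence $\int_{4\rho}^{1/2}D(s)\,ds/s\lesssim E$. Choose $s\in[4\rho,\rho^{1/2}]$ with $D(s)\lesssim E/\log(1/\rho)$, and put $t=s/4$. By 2.3(1) on $\mathbf U(0,s/2)$,
$$t^2E(0,t)\lesssim D(s)+\Lambda^2s^2\lesssim\big(1/\log(1/\rho)+\rho\big)E .$$
This is at most $\eta^2E$ for small $\rho$. ∎

**5.2 Corollary.** *There is $0<\alpha<1$ such that*
$$t^2E(c,t)\lesssim(t/s)^{2\alpha}s^2E(c,s)$$
*whenever $0<t\le s$ and $(t/s)^{2\alpha-2}E(c,s)$ is sufficiently small.*

*Proof.* Take $\rho<1/2$ from 5.1 with $\eta=1/2$, and define $\alpha$ by $\rho^\alpha=1/2$. Starting from $s_0=s$, repeated application of 5.1 gives radii $s_{j+1}\in[\rho s_j,s_j/2]$ with
$$s_j^2E(c,s_j)\le(s_j/s)^{2\alpha}s^2E(c,s).$$
The smallness hypothesis allows the iteration to continue as long as $s_j\ge t$. Compare $t$ with the last such $s_j$. ∎

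**5.3 Lemma.** *For $0<\eta<1$ there is $\delta>0$ such that $E(c,s)\le\delta$ implies*
$$E(c,s/16)\lesssim\eta E(c,s)+\delta^{-2}\Big(s^{-m}\int_{\mathbf C(c,s)}\theta\,d\mu\Big)^2+\Lambda^2s^{2\beta}.$$
*The implicit constant does not depend on $\eta$.*

*Proof.* Let $E=E(0,1)$. We may assume $E>0$ and $\int\theta\,d\mu\le\delta E^{1/2}$, since otherwise the inequality is trivial.

Take $\rho$ from 5.1. For $x\in\mathbf U(0,1/4)$, apply 5.1 to $\mathbf U(x,1/2)$ and then 4.1 to the resulting ball. If $\delta$ is small, the support over $\mathbf U(x,\rho/4)$ thus consists of at most $Q$ pieces with $\operatorname{osc}\le d$, where $d=\Gamma\eta E^{1/2}$.

Let $(x,y)$ be a point of the support with $|x|<1/4$. Choose cut-off functions $\varphi$ on $\mathbf R^m$ and $\chi$ on $\mathbf R^{n-m}$ such that

- $\varphi=1$ on $\mathbf B(0,\rho/8)$, $\operatorname{spt}\varphi\subset\mathbf U(0,\rho/4)$, and $|D\varphi|\lesssim1/\rho$;
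- $\chi=1$ on $\mathbf B(y,d)$, $\operatorname{spt}\chi\subset\mathbf U(y,2d)$, and $|D\chi|\lesssim1/d$.

For $0\le t\le1$ define
$$f(t)=\int\varphi(x'-tx)\chi(y')\,d\mu(x',y').$$
Applying 1.1 to the piece containing $(x,y)$ gives $f(1)\gtrsim\rho^m$. Testing with the horizontal field $\varphi(x'-tx)\chi(y')\,x$ and using 1.2 gives
$$|f'(t)|\lesssim\int(\theta^2/\rho+\theta/d+\theta|\mathbf h|)\,d\mu\lesssim\delta/\rho+\delta/\eta .$$
For small $\delta$ we conclude that $f(0)>0$. So $y$ is within $2d$ of a height of the support over $\mathbf U(0,\rho/4)$.

All heights over $\mathbf U(0,1/4)$ are therefore covered by $Q$ balls of radius $3d$. By 2.2(2) and (2.5),
$$\int_{\mathbf C(0,1/8)}\theta^2d\mu\lesssim dE^{1/2}\lesssim\eta E .$$
Now apply 2.3(1) to $\mathbf U(0,1/8)$. ∎

**5.4 Theorem.** *The conclusions of Theorem A hold.*

*Proof.* Let $E=E(0,1)$. We fix a small $\eta$, then $\delta$ from 5.3, and then a constant $\lambda>0$ much smaller than $\delta$. Finally we take $E$ much smaller than $\lambda$.

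Extend $e$ by zero outside $\mathbf U(0,1)$. Let $\mathscr K$ be the family of maximal half-open dyadic cubes $K$ with $e(K)>\lambda\mathscr L^m(K)$. Outside their union, $e$ has a density bounded by $\lambda$. Let $g$ equal this density there, and let $g=e(K)/\mathscr L^m(K)$ on $K\in\mathscr K$. Then $g\le2^m\lambda$ and $\int g\le E$.

We verify the hypothesis of 1.3 for a ball $\mathbf U(x,s)\subset\mathbf U(0,1)$. Suppose first that $\mathbf U(x,s/2)$ meets a cube of $\mathscr K$ of diameter at least $s/64$. That cube occupies a definite fraction of $\mathbf U(x,s)$. Hence $(g^{1/2})^2_{x,s}\gtrsim\lambda\ge2^{-m}\sup g$, which suffices.

Otherwise all cubes meeting $\mathbf U(x,s/2)$ are smaller, and
$$\int_{\mathbf U(x,s/64)}g\le e(\mathbf U(x,s/32)),\qquad e(\mathbf U(x,s/2))\le\int_{\mathbf U(x,s)}g,\qquad\int_{\mathbf C(x,s/2)}\theta\,d\mu\lesssim\int_{\mathbf U(x,s)}g^{1/2}.$$
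The last inequality follows from (2.1), (2.3) and the Cauchy–Schwarz inequality, applied over each cube and, outside the cubes, in each fibre. In particular $E(x,s/2)\lesssim\lambda+\Lambda^2$, so 5.3 applies to $\mathbf U(x,s/2)$. It gives
$$(g)_{x,s/64}\lesssim\eta\,(g)_{x,s}+\delta^{-2}(g^{1/2})_{x,s}^2+\Lambda^2 .$$
For small $\eta$ this is the required hypothesis. Therefore
$$\int_{\mathbf U(0,3/4)}g^{1+\gamma_0}\lesssim E^{1+\gamma_0}.$$

Let $B$ be the union of the cubes of $\mathscr K$ which meet $\mathbf U(0,2/3)$. Each has measure less than $E/\lambda$, so $B\subset\mathbf U(0,3/4)$. Since $g>\lambda$ on $B$, we get $e(B)\lesssim E^{1+\gamma_0}$.

Over $\mathbf U(0,2/3)\setminus B$, 2.1 gives $\theta^2\le m\,g\circ\mathbf p$ almost everywhere and $\mathbf p_\#(\theta^2\mu)\le mg\mathscr L^m$. As $\theta$ is bounded,
$$\int_{\mathbf C(0,2/3)}\theta^{2+2\gamma_0}d\mu\lesssim e(B)+\int_{\mathbf U(0,3/4)}g^{1+\gamma_0}\lesssim E^{1+\gamma_0}.$$
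Applying this to $\mathbf U(a,3r/4)$ and using 2.3(1) proves the first inequality of Theorem A, with $q=2+2\gamma_0$.

For a Borel set $A\subset\mathbf U(0,1/2)$, Hölder's inequality gives
$$e(A)\le e(B)+\int_Ag\lesssim E^{1+\gamma_0}+\mathscr L^m(A)^{\gamma_0/(1+\gamma_0)}E .$$
This is the second inequality. ∎

**5.5 Remark.** Gehring's lemma was applied to Dirichlet minimisers in [DS2] and to stationary two-valued graphs in [HS]. The new input here is the height bound 4.1.

## 6. Approximation and linearisation

In this section we prove Theorems C and D. Theorem 4.1 provides the Lipschitz bound, and 5.4 controls the exceptional set.

**6.1 Theorem.** *The conclusions of Theorem C hold. The values of $f$ can be taken in the closed convex hull of the heights of the support.*

*Proof.* Let $E=E(0,1)$; by 4.1 we may assume $E>0$. Let $\gamma_1$ be the exponent $\gamma$ of Theorem A. Choose $0<\gamma\le\gamma_1$ with $(1-2\gamma)(1+\gamma_1)\ge1+\gamma$, and put $\lambda=E^{2\gamma}$. Define
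$$X=\mathbf U(0,1/4)\cap\{x:e(\mathbf U(x,s))\le\lambda s^m\text{ for }0<s\le1/4\},\qquad Y=\mathbf U(0,1/4)\setminus X .$$

By Vitali's lemma there is a disjoint union of balls $Y'\subset\mathbf U(0,1/2)$ with
$$\mathscr L^m(Y)\lesssim\mathscr L^m(Y')\lesssim e(Y')/\lambda\le E/\lambda .$$
Theorem A gives $e(Y')\lesssim(E/\lambda)^{\gamma_1}E$, hence $\mathscr L^m(Y)\lesssim E^{1+\gamma}$. Applied to $Y$, it then gives $e(Y)\lesssim E^{1+\gamma}$. Thus also $\mu(\mathbf p^{-1}[Y])\lesssim E^{1+\gamma}$.

Let $x\in X$. Then $E(x,s)\le2\lambda$ for $s\le1/4$. By 4.1 the fibre of the support over $x$ has at most $Q$ points. For small $s$, the support over $\mathbf U(x,s)$ splits into pieces, each containing exactly one of these points. By 2.3 their multiplicities are positive, have sum $Q$, and do not depend on $s$. Let $f(x)$ consist of the heights of the fibre with these multiplicities. Iterating 2.3(3) shows:

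(6.1) *If $x\in X$, $s\le1/4$, and $Z$ is a piece over $\mathbf U(x,s)$, then exactly $Q_Z$ values of $f(x)$ correspond to points of $Z$.*

Let $x,x'\in X$ be distinct and $s=8|x-x'|$. If $s\le1/4$, then 4.1 splits the support over $\mathbf U(x,s/2)$ into pieces with $\operatorname{osc}\lesssim s\lambda^{1/2}$. By 2.3(3) and (6.1), $f(x)$ and $f(x')$ have equally many values in each piece. If $s>1/4$, use the pieces over $\mathbf U(0,1/2)$ in the same way. In both cases
$$\mathscr G(f(x),f(x'))\lesssim\lambda^{1/2}|x-x'|.$$
Extend $f$ by Almgren's Lipschitz extension theorem, see [DS1, Theorem 1.7]. Then project each value onto the convex hull in question.

It remains to identify the multiplicities. Let $Z$ be a piece over some ball, with $N_Z$ as in 2.3. At almost every $x\in X$ in that ball, the density of $\mathbf p_\#(\mu\llcorner Z)$ is within $\Gamma\lambda$ of $N_Z(x)$, by (2.3). It is also within $\Gamma\lambda$ of the number of values of $f(x)$ in $Z$, by 2.3(1) and (6.1). These two integers are therefore equal. Countably many pieces suffice to isolate all points of all fibres over $X$, and $\mathbf p_\#\mu$ is absolutely continuous on $X$. Hence $V$ agrees with the graph of $f$ over $X$.

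On $X$ the density of $e$ is thus $\frac12|Df|^2(1+O(\lambda))$. Together with the bounds for $Y$, this gives the last assertion of Theorem C. ∎

**6.2 Theorem.** *The conclusions of Theorem D hold.*

*Proof.* Let $U=\mathbf U(0,1/4)$ and $u_j=f_j/\delta_j$, and let $X_j$ be as in 6.1. By Theorems A and C, the $u_j$ are bounded in $W^{1,q}(U)$ for some $q>2$. By [DS1, Proposition 2.11], a subsequence converges in $L^2$ to some $u\in W^{1,q}$. We may assume that $|Du_j|^2$ converges weakly in $L^{q/2}(U)$ to a function $g$. Then $\delta_j^{-2}\mathbf p_\#(\theta^2\|V_j\|)$ also converges to $g\mathscr L^m$ in $U$.

*Continuity.* Fix $x\in U$ and $s\le1/8$. For large $j$, 5.2 and 4.1 split the support of $\|V_j\|$ over $\mathbf U(x,s)$ into pieces with $\operatorname{osc}\lesssim s^\alpha\delta_j$. By 2.3(3) and (6.1), the oscillation of $u_j$ on $X_j\cap\mathbf U(x,s/2)$ is $\lesssim s^\alpha$. Hence $u$ is Hölder continuous with exponent $\alpha$. By 2.3(2), for large $j$, every height over $\mathbf U(x,s/2)$, divided by $\delta_j$, is within $\Gamma s^\alpha$ of a value of $u(x)$.

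*Convergence of the energy.* Let $x_0\in U$, and let $y_i$ be the distinct values of $u(x_0)$. By the last observation, over a fixed small ball about $x_0$ and for large $j$, the support splits into pieces near the heights $\delta_jy_i$. Put $v=y-\delta_jy_i$ on the $i$-th piece.

Test with $\varphi v-\frac12|v|^2\nabla\varphi$, where $\varphi=\varphi(x)$ is supported in that ball. This gives
$$\int\varphi\,\theta^2d\|V_j\|=\tfrac12\int|v|^2\operatorname{Lap}\varphi\,d\|V_j\|+o(\delta_j^2).$$
With $w=\mathscr G(u,u(x_0))$, we obtain in the limit
$$\int\varphi g\,d\mathscr L^m=\tfrac12\int w^2\operatorname{Lap}\varphi\,d\mathscr L^m.\tag{6.2}$$

Almost every $x_0$ is a Lebesgue point of $g$ and of $|Du|^q$, and a point of approximate differentiability of $u$, see [DS1, Corollary 2.7]. At such a point the functions $\xi\mapsto w(x_0+s\xi)/s$ converge in measure on the unit ball to $(\sum_l|Du_l(x_0)\xi|^2)^{1/2}$ as $s\to0+$. Here $l$ indexes the $Q$ values.

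Their gradients are bounded in $L^q$, so the convergence holds in $L^2$ by Poincaré's inequality. Using $\varphi((x-x_0)/s)$ in (6.2) and letting $s\to0+$ gives $g(x_0)=|Du(x_0)|^2$. Therefore $\int_U|Du_j|^2\to\int_U|Du|^2$.

*Stationarity.* Let $\Psi(x,y,L)$ be a polynomial of degree at most two in the matrix $L$, with bounded continuous coefficients. For large $\Gamma$, both $\Gamma(1+|L|^2)\pm\Psi$ are nonnegative and convex in $L$. By Jensen's inequality they define quasiconvex $Q$ integrands. Their integrals are therefore weakly lower semicontinuous by [DFS, Theorem 0.2]. Since the energies converge, so do the integrals of $\Psi$, summed over the $Q$ values.

Now test $\delta V_j$ with the horizontal fields $\delta_j^{-2}\varphi(x)$ and the vertical fields $\delta_j^{-1}\psi(x,y/\delta_j)$. In the first case subtract $Q\int\operatorname{div}\varphi\,d\mathscr L^m=0$. The exceptional sets and the higher order terms contribute $o(1)$ by Theorem C. The mean curvature contributes $o(1)$ by 1.2 and $\Lambda_j/\delta_j\to0$. The preceding paragraph allows passage to the limit, and gives
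$$\int\sum_l\big(|Du_l|^2\operatorname{div}\varphi-2Du_l\bullet(Du_l\circ D\varphi)\big)\,d\mathscr L^m=0,$$
$$\int\sum_lDu_l\bullet\big(D_x\psi(x,u_l)+D_y\psi(x,u_l)\circ Du_l\big)\,d\mathscr L^m=0 .$$
These are the inner and outer variation equations. ∎

## 7. Integral cycles

We conclude with the almost everywhere statement and with two examples which limit possible improvements.

**7.1 Theorem.** *The conclusions of Theorem E hold.*

*Proof.* Let $S$ be the current. At $\|V\|$ almost every $c$, the rescalings of $S$ and of $V$ converge to a plane with the same positive integer multiplicity $Q$. Assume $c=0$ and that this oriented plane is $T$.

By 1.1, the support in $\mathbf B(0,r)$ lies within distance $o(r)$ of $T$. For small $r$, the restriction of $S$ to $\mathbf U(0,7r/8)\times\mathbf B(0,r/8)$ therefore has no boundary in $\mathbf C(0,7r/8)$. By the constancy theorem and the convergence, its projection is $Q[\![\mathbf U(0,7r/8)]\!]$.

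The corresponding varifold thus satisfies the general hypotheses with $\Lambda^p=\int_{\mathbf B(0,r)}|\mathbf h|^pd\|V\|$, and its excess tends to zero with $r$. Apply Theorem A to boundedly many balls of radius $r/4$ whose halves cover $\mathbf B(0,r/2)\cap T$. This gives the asserted inequality.

At almost every point the first term on its right side is $O(r)$, by Menne's decay theorem for the quadratic tilt-excess [M2, 5.2(2)]. The second term is $O(r)$ at Lebesgue points of $|\mathbf h|^p$. ∎

**7.2 Remark.** For $Q\ge2$, consider the complex curves $\{(x,y)\in\mathbf C^2:y^Q=\delta^Qx\}$ as $\delta\to0+$. Their excess is comparable to $\delta^2$, and $\theta/\delta$ tends to a multiple of $|x|^{1/Q-1}$. Thus one needs $q<2Q/(Q-1)$ in Theorem A and $\alpha\le1/Q$ in 5.2. The same family shows that the power $E^{1/2}$ in Theorem B is optimal.

**7.3 Remark.** Rescalings of Enneper's surface in $\mathbf R^3$ satisfy the general hypotheses with $Q=3$, $\Lambda=0$ and arbitrarily small excess. They are unstable and have vertical tangent planes. Hence the exceptional set in Theorem C cannot be omitted, even for smoothly immersed minimal hypersurfaces.
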